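\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Sfr}{\mathfrak S}
\newcommand{\Mfr}{\mathfrak M}
\newcommand{\Nfr}{\mathfrak N}
\newcommand{\Xfr}{\mathfrak X}
\newcommand{\Cfr}{\mathfrak C}
\newcommand{\Zfr}{\mathfrak Z}
\newcommand{\hC}{\widehat{\mathcal C}}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sR}{\mathscr R}
\newcommand{\sX}{\mathscr X}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
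\newcommand{\X}{\mathcal X}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spm}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Algebraic models of coefficient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper takes up the coefficient spaces of Pappas and Rapoport \cite{PR}. These spaces, and the stacks of potentially semistable Galois representations which Emerton and Gee built from them, are formal objects: they are algebraic modulo each power of $p$. Our aim is to show that they are the $p$-adic completions of Artin stacks of finite type over $\Z_p$, and that the local model diagram and Kisin's resolution exist before completion.

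Fix a finite extension $K/\Q_p$ with residue field $k$ and ramification index $e$, and a uniformizer $\pi$ with minimal polynomial $E=E(u)$ over $W=W(k)$. For a $\Z_p$-algebra $R$ put $R_W=W\otimes_{\Z_p}R$ and $\Sfr_R=R_W[[u]]$, and write $\Sfr=W[[u]]$. Let $\phi$ be the $R$-linear endomorphism which is the Frobenius on $W$ and sends $u$ to $u^p$. Fix $d,h\geq1$. A \emph{$\Phi$-module of height $\leq h$} is a projective module $\Mfr$ of rank $d$ with an injective map $\Phi:\phi^*\Mfr\to\Mfr$ whose cokernel is killed by $E^h$.

On rings $R$ in which $p$ is nilpotent, the $\Phi$-modules of height $\leq h$ over $\Sfr_R$ form a stack $\hC_h$. Inverting $u$ gives a morphism
\[
\hat\theta:\hC_h\longrightarrow\hR
\]
to the stack of \'etale $\Phi$-modules, that is, of projective $R_W((u))$-modules $M$ of rank $d$ with an isomorphism $\phi^*M\simeq M$. (We follow \cite{EG1} in allowing all projective modules.) Let $M_h$ be the projective $\Z_p$-scheme of those $R_W[u]$-submodules of $(R_W[u]/E^h)^d$ which are direct summands over $R$. The main theorem of \cite{PR}, Theorem 0.1, says that each $\hC_h\otimes\Z/p^a$ is an Artin stack of finite type, that a torsor over $\hC_h$ under the positive loop group is formally smooth over $\widehat M_h$, and that $\hat\theta$ is representable and proper modulo each $p^a$.

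The presentation of $\hC_h\otimes\Z/p^a$ in \cite{PR} truncates power series at a level $n>eah/(p-1)$, which grows with $a$. Moreover, using the same definition on all $\Z_p$-algebras does not in general give an Artin stack of finite type (Remark \ref{naive}). We therefore use a different generic fiber.

For a $\Q_p$-algebra $B$, let $\Hh_h(B)$ be the groupoid of \emph{Hodge--Pink modules} $(D,\Phi_D,\Ll)$, cf.\ \cite{GL}, \cite{HH}. Here $D$ is a projective $B_W$-module of rank $d$, $\Phi_D:\phi^*D\to D$ is an isomorphism, and
\[
D[u]\subset\Ll\subset E^{-h}D[u]
\]
is a $B_W[u]$-submodule such that $E^{-h}D[u]/\Ll$ is projective over $B$. Thus $\Hh_h=[(G\times M_h)/G]_{\Q_p}$ with $G={\rm Res}_{W/\Z_p}GL_d$. For $h=1$ this is the stack of filtered $\Phi$-modules of \cite[\S5]{PR}, with $\Fil^1=E\Ll/ED[u]$. If $R$ is of finite type over $\Z_p$, with $p$-adic completion $\hat R$, there is a period functor $\hC_h(\hat R)\to\Hh_h(\hat R[1/p])$, and we set
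\[
\sC_h(R)=\hC_h(\hat R)\times_{\Hh_h(\hat R[1/p])}\Hh_h(R[1/p]).
\]

\begin{thm}\label{main}
Let $p$, $K$, $d$ and $h$ be arbitrary.

\smallskip
\noindent (i) The functor $\sC_h$ is represented by an Artin stack of finite type over $\Spec\Z_p$ with affine diagonal. Its $p$-adic completion is $\hC_h$ and its generic fiber is $\Hh_h$. The torsor of bases modulo $u^n$ over $\sC_h$ is an algebraic space if $n>eh/(p-1)$. For $d\geq2$ this bound is optimal.

\smallskip
\noindent (ii) Let $\Gg_n$ be the smooth affine group scheme $R\mapsto GL_d(R_W[u]/(uE)^n)$. For all large $n$ there is a diagram
\[
\sC_h\xleftarrow{\ {\rm pr}\ }Y_n\xrightarrow{\ \varphi\ }M_h
\]
in which $Y_n$ is an affine scheme of finite type over $\Z_p$, ${\rm pr}$ is a $\Gg_n$-torsor, and $\varphi$ is equivariant, smooth and surjective, of the same relative dimension as ${\rm pr}$.

\smallskip
\noindent (iii) There are closed immersions $\sR_1\subset\sR_2\subset\cdots$ of Artin stacks of finite type over $\Spec\Z_p$ with affine diagonals, such that $\hR$ is the $p$-adic completion of $\varinjlim_h\sR_h$. The morphism $\hat\theta$ is induced by a projective morphism $\theta:\sC_h\to\sR_h$ which is an isomorphism on generic fibers.
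\end{thm}

Here projective means representable and proper, with a relatively ample line bundle.

There is a parallel statement for $G_K=\Gal(\bar K/K)$. Let $\Oo$ be the ring of integers of a sufficiently large finite extension $F/\Q_p$, let $\lambda$ be a Hodge type and $\tau$ an inertial type, and let $L/K$ be a finite Galois extension such that $\tau$ is trivial on the inertia group of $L$. Write $\X^{\lambda,\tau}$ for the potentially semistable, resp.\ potentially crystalline, stack of this type from \cite{EG2}. Write $\mathcal D^{\lambda,\tau}$ for the Artin stack over $F$ of all filtered $(\Phi,N,\Gal(L/K))$-modules of this type, resp.\ of those with $N=0$.

\begin{thm}\label{galois}
For all $p$, $K$, $d$, $\lambda$ and $\tau$ there is a flat Artin stack $\sX^{\lambda,\tau}$ of finite type over $\Spec\Oo$, with affine diagonal, whose $p$-adic completion is $\X^{\lambda,\tau}$ and whose generic fiber is $\mathcal D^{\lambda,\tau}$. On points with values in finite flat $\Oo$-algebras, passage to the generic fiber is Fontaine's functor $D_{\rm st}$ over $L$. Moreover $\sX^{\lambda,\tau}\simeq[Z/GL_m]$ for some $m$ and some algebraic space $Z$ of finite type over $\Oo$.
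\end{thm}

As a consequence, the reduction modulo $p$ of such representations is governed by finitely many polynomial inequalities.

\begin{cor}\label{semialg}
Let $T$ be an affine $\bar\Q_p$-scheme of finite type with a family $(D_t)$ in $\mathcal D^{\lambda,\tau}(T)$, and let $\bar\rho:G_K\to GL_d(\bar\Ff_p)$ be continuous. The set of $t\in T(\bar\Q_p)$ such that $D_t$ comes from a Galois representation having a lattice with reduction $\bar\rho$ is a finite Boolean combination of sets $\{|f(t)|\leq|g(t)|\}$, with $f$ and $g$ regular functions on $T$.
\end{cor}

Let us compare this with earlier work. Emerton and Gee \cite{EG1}, \cite{EG2} proved that $\hR$ is ind-algebraic modulo $p^a$ and that $\X^{\lambda,\tau}$ is a $p$-adic formal algebraic stack. Versions of $\hC_h$ and of its local models with descent data, or for other groups, are studied in \cite{CL}, \cite{CEGS}, \cite{Hj}; these are again formal. For generic tame types, Le, Le Hung, Levin and Morra \cite{LLLM} model open pieces of potentially crystalline stacks on completions of algebraic varieties. Wang-Erickson \cite{WE} algebraizes families with fixed residual semisimplification over a pseudodeformation ring. The period morphism of \cite{PR} was studied by Hellmann \cite{He} and extended to all heights by Hartl and Hellmann \cite{HH}. For related period maps on analytic stacks of Galois representations see \cite[\S5]{EGH} and \cite{Wa}. For two-dimensional crystalline representations of $G_{\Q_p}$, a more precise form of Corollary \ref{semialg} is due to Rozensztajn \cite{Roz}.

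The idea of describing a model by its completion, its generic fiber and the map between them goes back to Artin \cite{Ar}, and was developed for algebraic spaces by Achinger and Youcis \cite{AY}. Such gluing does not in general preserve schemes, let alone affine schemes. The affineness in (ii) comes from the fact that the Taylor coefficients of the Frobenius matrix are algebraic functions. The quotient presentation in Theorem \ref{galois} comes from a bundle of Galois cohomology groups, which the Bloch--Kato logarithm extends over the generic fiber.

The paper is arranged as follows. Section 1 supplies the tools on gluing that we need. In section 2 we show that the period morphism is \'etale. Parts (i) and (ii) of Theorem \ref{main} are proved in section 3, and part (iii) in section 4. Section 5 treats Galois representations. Two points are left open: we give no explicit $n$ in (ii), and we do not know whether the $\sR_h$ are global quotients.

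\section{Period maps and gluing}

\subsection{}
Let $\Oo$ be the ring of integers of a finite extension $F/\Q_p$. An \emph{adic algebra} is a quotient of some $\Oo\langle x_1,\dots,x_n\rangle$. A \emph{test algebra} is a finite local $F$-algebra $B$. The ring $B^\circ$ of its elements integral over $\Oo$ contains the nilradical, and is the filtered union of the $\Oo$-orders $\Lambda\subset B$.

We use the following standard facts freely. An affinoid algebra embeds in the product of its test quotients, so a flat adic algebra embeds in the product of its finite flat quotients. Smoothness and \'etaleness of maps of rigid spaces can be checked by lifting along surjections of test algebras. If $R$ is of finite type over $\Oo$, then $R=\hat R\times_{\hat R[1/p]}R[1/p]$, and finitely generated (projective) $R$-modules are obtained by gluing such modules over $\hat R$ and $R[1/p]$, cf.\ \cite{Ar}.

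A \emph{formal stack} will mean a stack $\Xfr$ on $\Oo$-algebras in which $p$ is nilpotent, such that each $\Xfr\otimes\Z/p^a$ is an Artin stack of finite type with affine diagonal. We put $\Xfr(A)=\varprojlim\Xfr(A/p^a)$ for adic $A$, and $\Xfr(B^\circ)=\varinjlim\Xfr(\Lambda)$. A smooth map from an affine scheme to an Artin stack lifts over nilpotent thickenings of the stack \cite[Tag 0CKI]{St}. Hence $\Xfr$ has a smooth cover by some $\Spf A$ with $A$ adic.

\subsection{}
Let $U$ be an Artin stack of finite type over $F$ with affine diagonal. A \emph{period map} from $\Xfr$ to $U$ is a system of functors $j:\Xfr(A)\to U(A[1/p])$, compatible with maps of adic algebras. It defines a functor on $\Oo$-algebras of finite type,
\begin{equation}\label{glue}
\sX(R)=\Xfr(\hat R)\times_{U(\hat R[1/p])}U(R[1/p]).
\end{equation}
We call $j$ \emph{\'etale} if, for each surjection $B\to\bar B$ of test algebras,
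\[
\Xfr(B^\circ)\longrightarrow\Xfr(\bar B^\circ)\times_{U(\bar B)}U(B)
\]
is an equivalence. Both (\ref{glue}) and \'etaleness are compatible with fiber products.

For $x,y\in\Xfr(A)$, write $\Isom(x,y)=\Spf A'$ and $\Isom(jx,jy)=\Spec C'$. We say that $j$ has \emph{dense diagonal} if the induced map $C'\to A'[1/p]$ has dense image for all $A$, $x$, $y$.

We first recall the affine case, cf.\ \cite{AY}.

\begin{lemma}\label{affglue}
Let $\Xfr=\Spf A$ and $U=\Spec C$, and suppose that $j:C\to A[1/p]$ is \'etale with dense image. Then $\sX=\Spec R$ for an algebra $R$ of finite type with $\hat R=A$ and $R[1/p]=C$.
\end{lemma}

\begin{proof}
Let $R'=A\times_{A[1/p]}C$. Then $R'[1/p]=C$, and $R'\to A/p$ is onto by density. Choose a finitely generated subalgebra $R\subset R'$ with the same two properties. Then $\hat R\to A$ is onto. As $\Spm\hat R[1/p]$ is open in $U^{\rm an}$, the closed immersion $\Spm A[1/p]\to\Spm\hat R[1/p]$ is \'etale, so its image is the zero set of an idempotent $\epsilon$.

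Choose $c\in C$ with $c-\epsilon$ in the image of $p\hat R$. Then $c/p$ lifts to $R'$. Adjoining a lift to $R$ replaces $\Spm\hat R[1/p]$ by its subdomain $|c|\leq|p|$, which is $\Spm A[1/p]$. Now the kernel of $\hat R\to A$ is $p$-power torsion. The torsion of $\hat R$ is that of $R$, and the torsion of $R'$ injects into $A$. Hence $\hat R=A$. Finally, $\Spec R$ represents (\ref{glue}) because $R_1=\hat R_1\times_{\hat R_1[1/p]}R_1[1/p]$ for all $R_1$ of finite type.
\end{proof}

\begin{prop}\label{stackglue}
Suppose that $U$ is quasi-projective over some $BGL_n$, and that $j$ is \'etale with dense diagonal. Then $\sX$ is represented by an Artin stack of finite type over $\Oo$ with affine diagonal, with completion $\Xfr$ and generic fiber $U$.
\end{prop}

\begin{proof}
The two outer terms of (\ref{glue}) are stacks for the \'etale topology. Isomorphisms in the middle term descend, because $R\mapsto\hat R[1/p]$ is a sheaf. So $\sX$ is a stack. For $x,y\in\sX(R)$, Lemma \ref{affglue} applies to $\Isom(x,y)$, since $R[1/p]$ is dense in $\hat R[1/p]$. Thus the diagonal is affine and of finite type.

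It remains to find an atlas. We use tubular neighborhoods, in the manner of Kiehl \cite{Kie}. Cover $\Xfr$ by finitely many smooth maps $\Spf A\to\Xfr$ with $\Omega_{A/\Xfr}$ free. Fix one, of relative dimension $m$, and put $S=A[1/p]$.

\emph{Step 1.} The map $\Spec S\to U$ factors as $\Spec S\xrightarrow{i}V=\Spec C\to U$, where $V\to U$ is smooth, $\Omega_{V/U}$ is free, and $C$ has dense image in $S$.

Indeed, a projective module is the image of an idempotent matrix. So $\Spec S\to U$ lifts to the quasi-projective scheme
\[
U\times_{BGL_n}\bigl(GL_{n+n'}/(GL_n\times GL_{n'})\bigr)
\]
for some $n'$, and this scheme is smooth over $U$. It lifts further to an affine torsor under a vector bundle over this scheme (Jouanolou's trick). Passing to a vector bundle over the latter makes the differentials free, and multiplying by an affine space gives density.

\emph{Step 2.} The smooth affine $S$-scheme $P=\Spec S\times_UV$ has a section $\sigma$ given by $i$, with free conormal module. Choose functions $t_1,\dots,t_r$ on $P$ which vanish on $\sigma$ and give a basis of this module. Then $P\to\mathbb A^r_S$ is \'etale along $\sigma$. The pair $(\varinjlim_\nu S\langle t/p^\nu\rangle,(t))$ is henselian: any finite subset of the ideal lies in the image of $pA\langle t/p^\nu\rangle$ for large $\nu$, where Hensel's lemma applies. After rescaling $t$, we therefore get a section of $P\to\mathbb A^r_S$ over $S\langle t\rangle$ extending $\sigma$. In particular, $i$ extends to a $U$-morphism $q:\Spec S\langle t\rangle\to V$.

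Since $j$ is \'etale, the projection $P^{\rm an}\to V^{\rm an}$ is smooth. For the same reason, the generic fiber of $\Spf A\times_\Xfr\Spf A$ is \'etale over the pull-back of $P^{\rm an}$ along $i$; the diagonal maps to $\sigma$. Hence $\sigma^*\Omega_{P^{\rm an}/V^{\rm an}}\simeq\Omega_{A/\Xfr}[1/p]$ is free of rank $m$. It is generated by the $dt_l$, because $\Spm S\to V^{\rm an}$ is unramified by density. Choose $S$-linear forms $f_1,\dots,f_m$ in $t$ whose differentials are a basis. Then
\[
(q,f):\Spm S\langle t/p^\nu\rangle\longrightarrow(V\times\mathbb A^m)^{\rm an}
\]
is \'etale along $t=0$, and so everywhere if $\nu$ is large.

\emph{Step 3.} For large $\nu$, the functions on $V\times\mathbb A^m$ are dense in $S\langle t/p^\nu\rangle$.

Choose generators $c_l$ of this ring of functions whose values at $t=0$ lie in the image of $A$ and generate it topologically. After rescaling $t$, they define a map $F\langle x\rangle\to S\langle t\rangle$, $x_l\mapsto c_l$. It is surjective modulo $(t)$ and unramified along $t=0$, hence surjective modulo $(t)^2$. So its image contains elements $b_l\equiv a_l \bmod (t)$, for a finite set of topological generators $a_l$ of $A$, and elements $g_l\equiv t_l\bmod(t)^2$. For large $\nu$, both $b_l-a_l$ and $(g_l-t_l)/p^\nu$ lie in the image of $pA\langle t/p^\nu\rangle$. Then the $b_l$ and the $g_l/p^\nu$ generate $S\langle t/p^\nu\rangle$ topologically, as required.

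\emph{Step 4.} By Lemma \ref{affglue}, $\Spf A\langle t/p^\nu\rangle$ and $V\times\mathbb A^m$ glue to an affine scheme of finite type, which maps to $\sX$. Let $Y$ be the disjoint union of these schemes and of an affine atlas of $U$. The representable map $Y\to\sX$ is of finite type. It is smooth and surjective modulo each $p^a$ and after inverting $p$, hence it is smooth and surjective. Thus $\sX$ is the quotient of $Y$ by the smooth groupoid $Y\times_\sX Y$. Its completion and generic fiber are read off from (\ref{glue}).
\end{proof}

\subsection{}
We also need criteria for properness and for affineness. All algebraic spaces below are quasi-compact and quasi-separated.

\begin{lemma}\label{proper}
Let $f:Z'\to Z$ be a morphism of algebraic spaces of finite type over $\Oo$ which is proper on the special and on the generic fibers. Suppose that
$Z'(\Oo_{F'})\to Z(\Oo_{F'})\times_{Z(F')}Z'(F')$
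is bijective for all finite extensions $F'/F$. Then $f$ is proper.
\end{lemma}

\begin{proof}
The hypotheses pass to the diagonal of $f$, so it suffices to treat separated $f$. By \cite{CLO}, $Z'$ is open and dense in a proper $Z$-space $\bar Z$. Each of the two fibers of $Z'$ is closed in the corresponding fiber of $\bar Z$. Hence the generic fibers agree, and a closed point of $\bar Z\setminus Z'$ lies in the closure of the generic fiber. There is then an $\Oo_{F'}$-point of $\bar Z$ through it. Its generic point also extends to an $\Oo_{F'}$-point of $Z'$ with the same image in $Z$. This contradicts the separatedness of $\bar Z\to Z$.
\end{proof}

\begin{lemma}\label{affine}
Let $Z$ be an algebraic space over $\Z_p$, not necessarily of finite type. Suppose that $Z_{\Q_p}$ and $Z_{\Ff_p}$ are affine, and that every function on $Z_{\Ff_p}$ lifts to $Z$. Then $Z$ is affine.
\end{lemma}

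\begin{proof}
A quasi-coherent $p$-power torsion sheaf is a filtered union of successive extensions of sheaves on $Z_{\Ff_p}$, so it has no higher cohomology. Neither has $\mathcal F[1/p]$, for any quasi-coherent $\mathcal F$. Hence $H^2(\mathcal F)=0$, and $H^1(\mathcal F)$ is $p$-power torsion.

Multiplication by $p$ on $H^1(\Oo_Z)$ factors as $H^1(\Oo_Z)\to H^1(p\Oo_Z)\to H^1(\Oo_Z)$. The first map is injective because $H^1(\Oo_Z[p])=0$, and the second by hypothesis. So $H^1(\Oo_Z)=0$. Since $\mathcal F[1/p]$ is generated by global sections, $\mathcal F$ receives a map with torsion cokernel from a free sheaf. As $H^1$ is right exact, $H^1(\mathcal F)=0$. Now apply Serre's criterion \cite[Tag 07V6]{St}.
\end{proof}

\section{The period morphism for $\Phi$-modules}

\subsection{}
Let $\T$ be the ring of rigid functions on the disk $|u|\leq|\pi|$ over $W[1/p]$, with its supremum norm. For an affinoid algebra $S$ put $\T_S=S\hat\otimes_{\Q_p}\T$. For adic $A$ there is a natural map $\Sfr_A\to\T_{A[1/p]}$. The element $\phi(E)$ is a unit of $\T$, and
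\begin{equation}\label{contract}
\|\phi^n(f)\|\leq|\pi|^{p^n-1}\|f\|\qquad\text{for }f\in u\T_S.
\end{equation}
The following is a version on a closed disk of constructions in \cite[\S1.2]{Ki1}, \cite{GL} and \cite{HH}.

\begin{prop}\label{dwork}
Send a Hodge--Pink module over $S$ to $\M=\Ll\otimes_{S_W[u]}\T_S$, with
\[
\Phi:\phi^*\M=\phi^*D\otimes\T_S\xrightarrow{\ \Phi_D\ }D\otimes\T_S\subset\M.
\]
This is an equivalence of $S$-linear categories onto the $\Phi$-modules of height $\leq h$ over $\T_S$.
\end{prop}

\begin{proof}
Given $\M$, put $\N=\Phi(\phi^*\M)$ and $D=\M/u\M=\N/u\N$. Since $\phi(E)$ is a unit, $\Phi:\phi^*\N\to\N$ is an isomorphism. Consider the operator $s\mapsto\Phi\circ\phi^*s\circ\Phi_D^{-1}$ on $S_W$-linear maps $D\to\N$. By (\ref{contract}), on maps with values in $u\N$ its $n$-th power has norm at most $c^n|\pi|^{p^n-1}$, for a constant $c$. So there is a unique $\Phi$-equivariant section $\xi:D\to\N$. The same estimate shows that $\xi$ commutes with all homomorphisms.

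The induced map $\xi:D\otimes\T_S\to\N$ is bijective modulo $u$, hence on some smaller disk. For large $n$, $\phi^n$ maps our disk into the smaller one, and $\xi=\Phi^n\circ\phi^{n*}\xi\circ\Phi_D^{-n}$. Hence $\xi$ is bijective. As $\T_S/E^h=S_W[u]/E^h$, the inclusions $\N\subset\M\subset E^{-h}\N$ define $\Ll$. The quotient $E^{-h}\N/\M$ is flat over $S$, because $\M\to E^{-h}\N$ is a map of flat modules which stays injective modulo each maximal ideal. This gives an inverse functor.
\end{proof}

Base change along $\Sfr_A\to\T_{A[1/p]}$ therefore defines a period map $j$ from $\hC_h$ to $\Hh_h$. This is the map used in the introduction.

\subsection{}
Put $\Qq=\T/\Sfr[1/p]$. The rings $\T$ and $\Sfr[1/p]$ have the same quotients by $u$ and by $E$, so these two elements act bijectively on $\Qq$.

\begin{lemma}\label{key}
Let $\Nfr$ be a finite free $\Sfr$-module and $\Psi:\Nfr\to\Nfr[1/E]$ a $\phi$-linear map. Then $1-\Psi$ is bijective on $\Nfr\otimes_\Sfr\Qq$.
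\end{lemma}

\begin{proof}
Write $\Nfr=\Sfr^r$ and $\Psi(x)=E^{-b}C\phi(x)$ with $C\in {\rm M}_r(\Sfr)$. Let $\delta(f)$ be the quotient in the Weierstrass division of $f$ by $E^b$. The operator $\delta$ is bounded on $\T$, preserves $\Sfr$, and induces $E^{-b}$ on $\Qq$. Hence the conjugate $u^{-n}\Psi u^n$ of $\Psi$ on $\Qq^r$ is induced by
\[
\Theta(x)=\delta\bigl(u^{(p-1)n}C\phi(x)\bigr).
\]
Take $n$ large. Then $\Theta$ has norm $<1$ on $\T^r$, so $1-\Theta$ is bijective there. On $\Sfr^r/p$ we have $\Theta(x)=u^{(p-1)n-eb}C\phi(x)$, which raises the $u$-adic order. So $1-\Theta$ is bijective on $\Sfr^r/p$, hence on $\Sfr^r$ and on $\Sfr^r[1/p]$. The claim follows.
\end{proof}

\begin{prop}\label{etale}
The period map from $\hC_h$ to $\Hh_h$ is \'etale.
\end{prop}

\begin{proof}
Let $\bar B=B/I$ be a quotient of a test algebra. We may assume $I^2=0$. The rings $\Sfr_\Lambda=\Sfr\otimes_{\Z_p}\Lambda$ are semilocal, so our modules over them are free. Note that $\Sfr\otimes B^\circ$ is the inverse image of $\Sfr\otimes\bar B^\circ$ in $\Sfr\otimes B$.

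Let $\Mfr$, $\Mfr'$ be $\Phi$-modules over an order $\Lambda\subset B$. Apply the injectivity in Lemma \ref{key} to $\Hom_{\Sfr_\Lambda}(\Mfr,\Mfr')$. It shows that every $\Phi$-equivariant map over $\T_B$ is defined over $\Sfr\otimes B$. If it is integral modulo $I$, it is defined over $\Sfr\otimes B^\circ$. Applied to an isomorphism and to its inverse, this proves full faithfulness.

An object of $\hC_h(\bar B^\circ)\times_{\Hh_h(\bar B)}\Hh_h(B)$ is given by matrices $X,X'\in {\rm M}_d(\T_B)$ with $XX'=X'X=E^h$, whose reductions $\bar X,\bar X'$ have entries in $\Sfr_{\bar\Lambda}$ for an order $\bar\Lambda\subset\bar B$. Their classes $[X]$, $[X']$ modulo $\Sfr\otimes B$ lie in ${\rm M}_d(\Qq\otimes I)$. A change of basis by $1+y$, with $y\in {\rm M}_d(\T\otimes I)$, replaces $X$ by
\[
X+\bigl(y-\bar X\phi(y)\bar X^{-1}\bigr)\bar X.
\]
Apply Lemma \ref{key} to ${\rm M}_d(\Sfr\otimes I_0)$, where $I_0\subset I$ is a $\bar\Lambda$-stable lattice. It shows that we can arrange $[X]=0$. Then $XX'=E^h$ gives $\bar X[X']=0$, so $[X']=0$. Thus $X$ and $X'$ have entries in $\Sfr\otimes B^\circ$, which proves essential surjectivity.
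\end{proof}

\subsection{}
We check density for all our stacks at once. By \cite[\S5.4]{EG1} and \cite[\S3]{EG2}, the stacks of $\Phi$-modules of height $\leq h$, of \'etale $\Phi$-modules, and of \'etale $(\phi,\Gamma)$-modules have affine diagonals of finite presentation, in every rank.

\begin{lemma}\label{dense}
Let $\Xfr$ be a formal stack which is a full substack of one of these three stacks, and let $U$ be $\Hh_h$ or $\mathcal D^{\lambda,\tau}$. Suppose that $j$ comes from $A$-linear functors which are defined on all homomorphisms, commute with base change, and are faithful when $A=\Oo_{F'}$ with $F'/F$ finite. Then $j$ has dense diagonal.
\end{lemma}

\begin{proof}
Let $x,y\in\Xfr(A)$. Over $A/p^a$ the functor $\Hom(x,y)$ is closed in ${\rm Aut}(x\oplus y)$, so it is an affine scheme of finite type. Write the underlying modules as summands of free modules, so that homomorphisms become matrices of Laurent series. Their poles are bounded by that of the universal homomorphism. The conditions on such a matrix are $A$-linear equations, each in finitely many coefficients. Hence $\Hom(x,y)=\Spec\Sym Q_a$ for an $A/p^a$-module $Q_a$, which must be finitely generated. In the limit we get a finite $A$-module $Q$ with $\Hom(x_{A'},y_{A'})=\Hom_A(Q,A')$ for all adic $A$-algebras $A'$.

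Similarly $\Hom(jx,jy)=\Spec\Sym Q'$ for a finite $A[1/p]$-module $Q'$. Applying $j$ to the universal homomorphism gives a map $Q'\to(\Sym Q)^\wedge[1/p]$. It lands in degree one, since $j$ commutes with scalars. For each $A\to\Oo_{F'}$ the dual map $\Hom(Q,F')\to\Hom(Q',F')$ is injective, by faithfulness. Hence $Q'\to Q[1/p]$ is onto, and $\Sym Q'$ has dense image. In both $\Xfr$ and $U$, the functor of isomorphisms is closed in the product of the functors of homomorphisms in the two directions. The lemma follows.
\end{proof}

\section{Algebraic models and local models}

\subsection{}\label{bases}
The stack $\Hh_h$ is quasi-projective over the stack classifying the underlying vector bundle of $D$. By Propositions \ref{stackglue} and \ref{etale} and Lemma \ref{dense}, $\sC_h$ is an Artin stack of finite type with affine diagonal, with completion $\hC_h$ and generic fiber $\Hh_h$.

Consider a point of $\sC_h(R)$, with components $\Mfr$ and $(D,\Phi_D,\Ll)$, and let $P=u^aE^b$. Over $\hat R[1/p]$, the modules $\Mfr/P$ and $\Ll/P$ are both identified with $\M/P$. So they glue to a projective $R_W[u]/P$-module $\Mfr_P$ of rank $d$. Let $Z_n$, resp.\ $Y_n$, be the torsor over $\sC_h$ of bases of $\Mfr_{u^n}$, resp.\ of $\Mfr_{(uE)^n}$.

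Let $n>eh/(p-1)$. In characteristic $0$, an automorphism which is trivial on $\Ll/u=D$ is trivial. Over an $\Ff_p$-algebra, let $X$ be the matrix of $\Phi$, and let $1+y$ be an automorphism, so that $y=X\phi(y)X^{-1}$. If $u^m$ divides $y$ with $m\geq n$, then so does $u^{pm-eh}$, and $pm-eh>m$. Hence $y=0$. Thus all stabilizer group schemes of $Z_n$ are trivial, and $Z_n$ is an algebraic space.

If $d\geq2$ and $n\leq eh/(p-1)$, then $X={\rm diag}(1,u^{(p-1)n},1,\dots,1)$ defines an $\Ff_p$-point of $\sC_h$. It has the automorphism $1+u^ne_{12}$, so $Z_n$ is not an algebraic space. This proves Theorem \ref{main} (i).

\subsection{}\label{coker}
The modules $\Mfr/\Phi(\phi^*\Mfr)$ and $\Ll/D[u]$ are projective over $\hat R$ and $R[1/p]$ respectively, and both become $\M/\N$ over $\hat R[1/p]$. They glue to a quotient of $\Mfr_{E^h}$ which is projective over $R$. We denote its determinant by $\omega$; it is a line bundle on $\sC_h$. For $n\geq h$, the kernel of this quotient defines an equivariant map $\varphi:Y_n\to M_h$.

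The $Y_n$ are algebraic spaces for large $n$, with affine transition maps. Let $Y_\infty$ be their limit. Put $\Sfr'_R=\varprojlim_n R_W[u]/(uE)^n$, and consider the affine scheme
\[
\widetilde M(R)=\{(X,X')\in {\rm M}_d(\Sfr'_R)^2\mid XX'=X'X=E^h\}.
\]
Taking the image of $X$ makes $\widetilde M$ a torsor over $M_h$ under $\varprojlim\Gg_n$. Indeed, a point of $M_h(R)$ is the same as a projective module between $E^h(\Sfr'_R)^d$ and $(\Sfr'_R)^d$, and $X$ is a basis of it.

\begin{lemma}\label{fibers}
The spaces $Y_\infty$ and $\widetilde M$ become isomorphic over $M_h$ after base change to any $\Z/p^a$, and also after base change to $\Q_p$.
\end{lemma}

\begin{proof}
If $p$ is nilpotent in $R$, then $\Sfr'_R=\Sfr_R$, and we take for $X$ the matrix of $\Phi$.

If $p$ is invertible in $R$, a point of $Y_\infty$ is a Hodge--Pink module with a basis of $\Ll\otimes\Sfr'_R$. This induces a basis of $D=\Ll/u$. Let $\Xi$ be the matrix of the inclusion $D\otimes\Sfr'_R\subset\Ll\otimes\Sfr'_R$, so that $\Xi(0)=1$, and put $X=\Xi\Phi_D$. Conversely, $X$ determines $\Phi_D=X(0)$, which is invertible because $E(0)$ is, and then $\Xi=X\Phi_D^{-1}$ determines $\Ll$ with its basis.
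\end{proof}

These isomorphisms are not claimed to be compatible with one another.

\begin{prop}
For large $n$, the space $Y_n$ is an affine scheme.
\end{prop}

\begin{proof}
Both fibers of $Y_\infty$ are affine by Lemma \ref{fibers}. We show that functions on the special fiber lift.

The maps $\Phi$ and $E^h\Phi^{-1}$ of $\Mfr$ can be reduced modulo $u^m$. On $\Ll/u^m=D[u]/u^m$ we have the maps $\Phi_D$ and $E^h\Phi_D^{-1}$. By Proposition \ref{dwork} they agree over $\hat R[1/p]$, so they glue to maps between $\phi^*\Mfr_{u^m}$ and $\Mfr_{u^m}$. The coefficients of their matrices are global functions on $Y_\infty$. On the special fiber, as $m$ varies, they give all the coefficients of $X$ and $X'$, and these generate the ring of functions of $\widetilde M_{\Ff_p}$.

By Lemma \ref{affine}, $Y_\infty$ is affine. Hence so is $Y_n$ for large $n$, by \cite[Tag 07SQ]{St}.
\end{proof}

\begin{prop}
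For large $n$, the map $\varphi:Y_n\to M_h$ is smooth and surjective, with the same relative dimension as $\Gg_n$.
\end{prop}

\begin{proof}
In an Artin local ring, $p$ is nilpotent or invertible, and a point of $Y_n$ with values in such a ring lifts to $Y_\infty$. So surjectivity and the infinitesimal criterion for smoothness follow from Lemma \ref{fibers}.

Let $X$ be a point of $Y_\infty$ over a field $\kappa$, and put $\mathfrak g={\rm M}_d(\Sfr'_\kappa)$ and $P=(uE)^n$. The tangent space at $X$ to the fiber of $Y_\infty\to M_h$ is $X\mathfrak g$. For $Y_n$ we must divide by the image of $P\mathfrak g$ under the infinitesimal action. This is $y\mapsto yX$ in characteristic $0$, and $y\mapsto(y-X\phi(y)X^{-1})X$ in characteristic $p$. In the second case $y\mapsto X\phi(y)X^{-1}$ raises the $u$-adic order on $P\mathfrak g$, as in \S\ref{bases}. So the image is $P\mathfrak gX$ in both cases. The spaces $\mathfrak g/X\mathfrak g$ and $\mathfrak g/\mathfrak gX$ both have dimension $d\cdot\dim\Sfr'_\kappa/(\det X)$. Hence $\dim X\mathfrak g/P\mathfrak gX=\dim\mathfrak g/P\mathfrak g$.
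\end{proof}

This proves Theorem \ref{main} (ii). Pulling back a local model $M^{\rm loc}_{\mu,K}$ contained in $M_h$, over the integers of the reflex field, gives the same result for the stack $\hC_{\mu,K}$ of \cite[\S3]{PR}.

\begin{Remark}\label{naive}
In \cite{PR} the formal stack is obtained by completing the stack $\mathcal C_{d,K}$ of $\Phi$-modules of height $\leq1$ over $\Sfr_R$, for all $\Z_p$-algebras $R$. That stack cannot replace $\sC_1$. Take $K=\Q_p$ and $d=2$. If $p$ is invertible in $R$, then $E$ is a unit of $\Sfr_R$, and $u$-adic iteration shows that each $\Phi$-module is canonically extended from its reduction modulo $u$. So the generic fiber of $\mathcal C_{2,\Q_p}$ is $[GL_2/GL_2]$, of dimension $0$. But modulo each $p^a$ there is a component which is smooth of relative dimension $1$ over $\Z/p^a$. This cannot happen for an Artin stack locally of finite type over $\Z_p$.
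\end{Remark}

\section{\'Etale $\Phi$-modules and Kisin's resolution}

\subsection{}\label{setup}
We use the following results of \cite[\S5.4]{EG1}. The morphism $\hat\theta:\hC_h\to\hR$ is representable and proper. The scheme-theoretic image $\mathcal R^a_h$ of $\hC_h\otimes\Z/p^a$ is a closed substack of $\hR$, and is an Artin stack of finite type. Finally, $\hR\otimes\Z/p^a=\varinjlim_h\mathcal R^a_h$.

We also use Kisin's theorem \cite[Prop.\ 2.1.12]{Ki1}: the functor from finite free $\Phi$-modules of finite height over $\Sfr$ to \'etale $\Phi$-modules is fully faithful. It implies:
\begin{equation}\label{ff}
\text{over a flat adic algebra, $\hat\theta$ is bijective on homomorphisms.}
\end{equation}
Indeed, locally a homomorphism of the associated \'etale $\Phi$-modules is a matrix of Laurent series. The coefficients of the negative powers of $u$ vanish in every finite flat quotient, hence are zero.

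For use in section 5 we work slightly more generally. Let $\mathcal Y$ be an inductive limit, along closed immersions, of Artin stacks of finite type over the rings $\Oo/p^a$ with affine diagonals. Let $\mathcal Y\to\hR$ be a morphism, and let
\[
\Cfr\subset\mathcal Y\times_{\hR}\hC_h
\]
be a closed substack which is a formal stack. Let $\mathcal Z^a\subset\mathcal Y$ be the scheme-theoretic image of $\Cfr\otimes\Z/p^a$, and put $\Zfr=\varinjlim_a\mathcal Z^a$. For the following proposition compare \cite[App.\ A]{EG2} and \cite[Prop.\ 1.6.4]{Ki2}.

\begin{prop}\label{image}
a) The line bundle $\omega$ is relatively ample for $\Cfr\to\mathcal Y$.

b) $\Zfr$ is a formal stack.

c) For $z\in\Zfr(A)$, with $A$ adic, the fiber $\Cfr_z$ is the completion of a projective $A$-scheme $C_z$, and $C_z[1/p]\to\Spec A[1/p]$ is an isomorphism. In particular $\Cfr(B^\circ)\simeq\Zfr(B^\circ)$ for all test algebras $B$.
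\end{prop}

\begin{proof}
a) By properness it suffices to consider a fiber of $\hat\theta$ over a field. It is a closed subscheme of an affine Grassmannian of lattices $\Mfr$. Choose a fixed $\Phi$-stable lattice $\Nfr$ contained in all of them. The line bundle $\ell=\det(\Mfr/\Nfr)$ has ample inverse, by the Pl\"ucker embedding. As a vector bundle, $\phi^*(\Mfr/\Nfr)$ is a sum of $p$ copies of $\Mfr/\Nfr$. Filtering $\Mfr/\Phi(\phi^*\Nfr)$ in two ways gives $\omega\otimes\ell^p\simeq\ell$. So $\omega\simeq\ell^{1-p}$ is ample.

b) The inclusions $\mathcal Z^a\subset\mathcal Z^{a+1}$ are nilpotent thickenings. Choose smooth covers $\Spec A_a\to\mathcal Z^a$, each the pull-back of the next, and put $A=\varprojlim A_a$. Let $C_a$ be the pull-back of $\Cfr\otimes\Z/p^a$ to $A_a$. Then $C_a=C_{a+1}\otimes\Z/p^a$, and $A_a\to\Gamma(C_a,\Oo)$ is injective.

Choose a map $\Oo\langle x_1,\dots,x_n\rangle\to A$ which is onto $A_1$. By a) and Grothendieck's existence theorem, the $C_a$ are the reductions of a projective $\Oo\langle x\rangle$-scheme. By the theorem on formal functions, $\varprojlim\Gamma(C_a,\Oo)$ is a finite $\Oo\langle x\rangle$-module, and its limit topology is the $p$-adic one. By the Artin--Rees lemma the same is true of its submodule $A$. So each $A/p^a$ is a quotient of some $A_b$, and $\Zfr\otimes\Z/p^a=\mathcal Z^b\otimes\Z/p^a$ for large $b$.

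c) The scheme $C_z$ exists by a) and the existence theorem. By properness, $C_z(B)=\Cfr_z(B^\circ)$ for each test algebra $B$ over $A[1/p]$. This set has at most one element, by (\ref{ff}). So $C_z[1/p]\to\Spec A[1/p]$ is proper, unramified and injective on geometric closed points, hence a closed immersion.

For the cover constructed in b), $A$ injects into $\Gamma(C_z,\Oo)$, so this closed immersion is an isomorphism. Any point of $\Zfr(\Lambda)$, with $\Lambda$ an order, lifts to that cover after a finite \'etale extension of $\Lambda$. Thus, for arbitrary $z$, the ideal of $C_z[1/p]$ vanishes in every test quotient of $A[1/p]$, and so it is zero.
\end{proof}

\subsection{}\label{descend}
Suppose we are given a period map $j$ from $\Cfr$ to $U$, where $U$ is $\Hh_h$ or $\mathcal D^{\lambda,\tau}$. It factors through $\Zfr$, as follows. For $z\in\Zfr(A)$, cover the flat part of $\Cfr_z$ by affine opens. By Proposition \ref{image} their generic fibers form an admissible affinoid cover of $\Spm A[1/p]$. On each of them $j$ gives an object of $U$. These objects consist of coherent sheaves and maps between them, so they glue to an object $j(z)$ of $U(A[1/p])$. The construction is independent of the cover, commutes with base change, and gives back the original map on $\Cfr$.

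Let $f:x\to y$ be a homomorphism between two families over $A$. By (\ref{ff}), it maps the one universal lattice into the other over the flat part of $\Cfr_x\times_A\Cfr_y$, whose generic fiber is again $\Spm A[1/p]$. Hence, if $j$ is a linear functor on $\Cfr$, it is one on $\Zfr$.

\subsection{}
We now prove Theorem \ref{main} (iii). Take $\mathcal Y=\hR$ and $\Cfr=\hC_h$, so that $\Zfr=\hR_h:=\varinjlim_a\mathcal R_h^a$. The period map from $\hR_h$ to $\Hh_h$ is \'etale by Propositions \ref{etale} and \ref{image}, and has dense diagonal by Lemma \ref{dense}. Proposition \ref{stackglue} gives an Artin stack $\sR_h$, and (\ref{glue}) gives a morphism $\theta:\sC_h\to\sR_h$.

This morphism is faithful, hence representable. It is proper on special fibers, is the identity of $\Hh_h$ on generic fibers, and is an equivalence on $\Oo_{F'}$-points by Proposition \ref{image}. Lemma \ref{proper}, applied over an atlas of $\sR_h$, shows that it is proper. The line bundle $\omega$ is ample on all its fibers, so it is relatively ample.

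The inclusions $\hR_h\subset\hR_{h+1}$ and $\Hh_h\subset\Hh_{h+1}$ give a monomorphism $\sR_h\to\sR_{h+1}$ which is a closed immersion on both fibers. An $\Oo_{F'}$-point of $\sR_{h+1}$ comes from a lattice $\Mfr$, and $\Mfr/\Phi(\phi^*\Mfr)$ has no $p$-torsion. If the generic point lies in $\Hh_h$, this module is killed by $E^h$, so the point lies in $\sR_h$. By Lemma \ref{proper} the monomorphism is proper, hence a closed immersion. Finally $\varinjlim_h\hR_h=\hR$ by \S\ref{setup}. This completes the proof of Theorem \ref{main}.\qed

\section{Potentially semistable representations}

\subsection{}
We let $\lambda$ record the jumps of the filtration on the covariant $D_{\rm dR}$. After a cyclotomic twist we may assume that they lie in $[0,h]$. In this section the symbols $W$, $\pi$, $E$, $\Sfr$, $\T$, $\hC_h$ and $\hR$ refer to the field $L$. Put $L_0=W[1/p]$. Fix a compatible system $\pi^\flat$ of $p$-power roots of $\pi$, generating an extension $L_\infty$, and embed $\Sfr$ in $A_{\inf}$ by $u\mapsto[\pi^\flat]$.

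We recall what we need from \cite[\S\S3, 4.5, 4.8]{EG2}, in particular from Theorem 4.8.12 there. The stack $\X_d$ of projective \'etale $(\phi,\Gamma)$-modules of rank $d$ for $K$ is an inductive limit as in \S\ref{setup}. Its points over finite $\Oo$-algebras are continuous representations of $G_K$. Restriction to $G_{L_\infty}$ extends to a linear functor $\X_d\to\hR$.

The closed substack $\X^{\lambda,\tau}\subset\X_d$ is a flat formal stack. Its points over finite flat $\Oo$-algebras are exactly the potentially semistable, resp.\ crystalline, representations of type $(\lambda,\tau)$. It is the scheme-theoretic image of a flat formal stack $\Cfr$ of Breuil--Kisin--Fargues $G_K$-modules, which is proper over $\X_d$.

A point of $\Cfr(A)$ above $M\in\X_d(A)$ is a $G_K$-stable lattice in the extension of $M$ to $W(\mathbb C_p^\flat)\hat\otimes A$. It has the form
\[
\Mfr^{\inf}=\Mfr\otimes_{\Sfr_A}(A_{\inf}\hat\otimes A)
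\]
for a uniquely determined lattice $\Mfr$ of height $\leq h$ in the image of $M$ in $\hR$. So $\Cfr\to\X_d\times_{\hR}\hC_h$ is a proper monomorphism, and we are in the situation of \S\ref{setup}, with $\Zfr=\X^{\lambda,\tau}$.

\begin{prop}\label{Dst}
There is a period map $\bD$ from $\X^{\lambda,\tau}$ to $\mathcal D^{\lambda,\tau}$ which equals $D_{\rm st}$ over $L$ on finite flat algebras. It is a linear functor, also for homomorphisms between families of different ranks and types.
\end{prop}

\begin{proof}
By \S\ref{descend} it suffices to define $\bD$ on $\Cfr(A)$ for flat $A$. Put $S=A[1/p]$. We will use the following remark.

\smallskip
\noindent$(*)$ Let $P$ be a finite projective $S$-module and $J\subset P^\vee$ a submodule. Suppose that, for each test algebra $B$ over $S$, the annihilator of $J$ in $P_B$ is free of a fixed rank $r$. Then $P^\vee/J$ is projective of rank $r$. Hence the annihilator of $J$ in $P$ is a direct summand whose formation commutes with base change.

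\smallskip
Indeed, the case of the residue field shows that $(P^\vee/J)_B$ is a quotient of $B^r$. Its $B$-dual is a submodule of $B^r$ of full length, so there are no relations.

Let $\mathbb B=B^+_{\max}=A_{\inf}\langle u^{e_L}/p\rangle[1/p]$, where $e_L$ is the ramification index of $L$. This is a Banach algebra containing $\T$. Put $\ell=\log[\pi^\flat]$, and recall that $D_{\rm st}$ can be computed with $\mathbb B[\ell,1/t]$. The module
\[
\mathcal W=\Mfr^{\inf}\otimes(S\hat\otimes_{\Q_p}\mathbb B)[\ell]
\]
carries actions of $G_K$, $\Phi$ and $N$. Write $\Mfr$ as a summand of a free module, and choose a Banach basis of $\mathbb B$. This gives a family of $S$-linear coordinates $\mathcal W\to S$. They separate elements, both over $S$ and after specialization to any test algebra $B$.

Let $\xi:D\to\M=\Mfr\otimes\T_S$ be as in Proposition \ref{dwork}, and put
\[
P=\bigoplus_{0\leq i<d}\xi(D)\ell^i\subset\mathcal W.
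\]
The map $P_B\to\mathcal W_B$ is injective for each $B$. Let $V_B$ be the Galois representation at $B$. Kisin's construction of the lattice attached to a semistable representation (\cite[\S1.2 and the proof of Prop.\ 2.1.5]{Ki1}, made covariant), together with its uniqueness (\ref{ff}), gives
\[
\mathcal W_B[1/t]=V_B\otimes\mathbb B[\ell,1/t],\qquad
\M_B\otimes_\T B^+_{\rm dR}=V_B\otimes B^+_{\rm dR},
\]
\[
\xi(D_B)=\bigl(L_0[\ell]\otimes_{L_0}D_{\rm st}(V_B)\bigr)^{N=0}.
\]
We have $N^d=0$ on $D_{\rm st}(V_B)$, because $N$ lowers slopes and there are at most $d$ slopes. So the last equality gives $D_{\rm st}(V_B)\subset P_B$.

Apply $(*)$ to the coordinates of the maps $g-1:P\to\mathcal W$, for $g\in G_L$. It shows that the invariant elements of $P$ form a direct summand $\bD$ with $\bD_B=D_{\rm st}(V_B)$. By $(*)$ with $r=0$, the coordinates themselves generate $P^\vee$. So there is a retraction $\rho:\mathcal W\to P$ made from finitely many of them. Each $w\in\mathcal W^{G_L}$ satisfies $w=\rho(w)$, since this holds at every $B$. Hence $\bD=\mathcal W^{G_L}$. In particular $\bD$ is functorial, and it inherits $\Phi$, $N$ and an action of $\Gal(L/K)$.

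The $E$-adic completion of $\T$ embeds in $B^+_{\rm dR}$, with $E$ mapping to a uniformizer. It contains $L$ and $\ell=\log(u/\pi)+\log\pi$. So $\bD\subset P$ induces maps of finite projective $S$-modules
\[
L\otimes_{L_0}\bD\longrightarrow\M/E^i\M,\qquad i\geq0.
\]
At $B$ the kernel is $\Fil^i$ of $L\otimes_{L_0}D_{\rm st}(V_B)$, which is free over $B$ of the rank prescribed by $\lambda$. By $(*)$ the kernels form a filtration by direct summands which commutes with base change. The remaining conditions defining $\mathcal D^{\lambda,\tau}$ hold because they hold at every $B$.
\end{proof}

\begin{prop}\label{Detale}
The period map $\bD$ is \'etale.
\end{prop}

\begin{proof}
We argue as in \cite[\S3.3]{Ki2}. Let $B$ be a test algebra with residue field $F'$. By compactness, a continuous homomorphism $G_K\to GL_d(B^\circ)$ takes values in some $GL_d(\Lambda)$. So $\X^{\lambda,\tau}(B^\circ)$ is the groupoid of representations $V_B$ of the given type, together with a stable lattice in $V_B\otimes_BF'$.

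By \cite{CF}, $D_{\rm st}$ is an exact equivalence between the representations which become semistable over $L$ and the weakly admissible modules. Being exact, it preserves and reflects flatness over $B$. An object of $\mathcal D^{\lambda,\tau}(B)$ is a successive extension of copies of its reduction to $F'$, so it is weakly admissible if that reduction is. Therefore
\[
\X^{\lambda,\tau}(B^\circ)\simeq\X^{\lambda,\tau}(\Oo_{F'})\times_{\mathcal D^{\lambda,\tau}(F')}\mathcal D^{\lambda,\tau}(B).
\]
Comparing this for $B$ and for a quotient $\bar B$ gives the claim.
\end{proof}

The stack $\mathcal D^{\lambda,\tau}$ is quasi-projective over the stack classifying the underlying vector bundle. So Lemma \ref{dense} and Proposition \ref{stackglue} produce $\sX^{\lambda,\tau}$. It is flat because its completion is flat.

\subsection{}
It remains to show that $\sX^{\lambda,\tau}$ is a global quotient. Bundles of extension classes are used on strata of $\X_d$ in \cite[\S5]{EG2}. We choose one which is defined on the whole stack.

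\begin{prop}
There is a vector bundle on $\sX^{\lambda,\tau}$ whose frame bundle is an algebraic space.
\end{prop}

\begin{proof}
Let $K'/K$ be unramified of degree $>d$. Induce to $G_K$ the $\Z_p$-dual of the Tate module of a Lubin--Tate group of $K'$, and twist by $\Z_p(-h-2)$. We get a crystalline $\Z_p$-representation $\beta$ with jumps in $\{h+2,h+3\}$. All Jordan--H\"older factors of $\beta\otimes\bar\Ff_p$ are induced from fundamental characters, and have dimension $[K':K]>d$.

\emph{The bundle on the completion.} By Tate duality, a mod $p$ representation $\bar\rho$ of dimension $\leq d$ has $H^i(G_K,\beta^\vee\otimes\bar\rho)=0$ for $i=0,2$. By the Euler characteristic formula, the functor
\begin{equation}\label{H1}
\bar\rho\longmapsto H^1(G_K,\beta^\vee\otimes\bar\rho)
\end{equation}
is therefore exact and faithful on such representations. The Herr complex of a family of $(\phi,\Gamma)$-modules is perfect, commutes with base change, and computes Galois cohomology for finite coefficients; its $H^1$ classifies extensions \cite[\S\S5.1--5.2]{EG2}. Hence, for $M\in\X^{\lambda,\tau}(A)$, the module $\mathcal V(M)={\rm Ext}^1(\beta_A,M)$ is finite projective over $A$ and commutes with base change. Here $\beta_A$ is the constant family.

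\emph{Extension over the generic fiber.} Put $\bD_K=(L\otimes_{L_0}\bD)^{\Gal(L/K)}$. We claim that there is a natural isomorphism
\begin{equation}\label{log}
\mathcal V(M)[1/p]\simeq\Hom_K\bigl(D_{\rm dR}(\beta),\bD_K(M)\bigr).
\end{equation}
We may assume that $A$ is flat. At a test algebra $B$, the representation $V'=\beta^\vee\otimes V_B$ has all jumps, and hence all Frobenius slopes, $\leq-2$. So the Bloch--Kato exponential $D_{\rm dR}(V')\to H^1(G_K,V')$ is injective \cite[\S3]{BK}. It is bijective by the Euler characteristic formula. In particular, every extension of $\beta_B$ by $V_B$ splits after tensoring with $B_{\rm cris}$. It is thus semistable over $L$, of a type $(\lambda',\tau')$ which depends only on $\lambda$, $\tau$ and $\beta$.

Now take a class in $\mathcal V(M)$, given by $0\to M\to M'\to\beta_A\to0$. All finite flat specializations of $M'$ lie in the closed substack of potentially semistable representations of type $(\lambda',\tau')$. As $A$ is flat, so does $M'$. Proposition \ref{Dst} gives a sequence
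\[
0\longrightarrow\bD(M)\longrightarrow\bD(M')\longrightarrow\bD(\beta_A)\longrightarrow0,
\]
which is exact since it is so at every $B$. It has a unique $\Phi$-equivariant splitting $s$, because $1-\Phi$ is bijective on $\Hom(\bD(\beta_A),\bD(M))$ at every point. By uniqueness, $s$ commutes with $\Gal(L/K)$. On $\bD_K$ there is a second splitting $s'$, with image $\Fil^{h+1}$.

Send the class to $s-s'$. At each $B$ this is, up to sign, the inverse of the exponential. So the map is linear, and it becomes bijective after inverting $p$. This proves (\ref{log}). The right side of (\ref{log}) is defined on all of $\mathcal D^{\lambda,\tau}$, so the two bundles glue to a vector bundle on $\sX^{\lambda,\tau}$.

\emph{Stabilizers.} On the generic fiber, automorphisms act faithfully on $\bD_K$. At a point $\bar\rho$ over a finite field, the stabilizer is the group scheme of units of the algebra ${\rm End}(\bar\rho)$, by the proof of Lemma \ref{dense}. This algebra acts faithfully on (\ref{H1}). So the frame bundle has trivial stabilizer group schemes at all points of finite type, and it is an algebraic space.
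\end{proof}

This completes the proof of Theorem \ref{galois}.

\subsection{}
We finally prove Corollary \ref{semialg}. Choose a smooth cover $Y\to\sX^{\lambda,\tau}$ by an affine scheme of finite type. The set $\Sigma\subset Y(\bar\Ff_p)$ of points whose representation is isomorphic to $\bar\rho$ is constructible, since the diagonal is of finite type. Every $\bar\Z_p$-point of $\sX^{\lambda,\tau}$ lifts to $Y$, by Hensel's lemma.

Consider the affine $\bar\Q_p$-scheme of finite type $T'=Y[1/p]\times_{\mathcal D^{\lambda,\tau}}T$. The set in the corollary is the projection to $T$ of the set of those points of $T'(\bar\Q_p)$ whose image in $Y$ has integral coordinates and reduces into $\Sigma$. It is therefore definable in the valued field $\bar\Q_p$. The corollary follows from elimination of quantifiers for algebraically closed valued fields \cite{Rob}.\qed

\end{document}
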